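# Wiener's lemma, growth and entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine on which groups the invertibility of a localized operator passes from $\ell^2$ to $\ell^p$. For finitely supported kernels this happens if and only if the group has subexponential growth. This is the converse of a classical theorem of Hulanicki. For kernels decaying against a weight $w$, under a Jaffard-type summability condition, it happens if and only if every stationary walk with finite entropy and finite $\log w$-moment has zero asymptotic entropy. The same criteria decide when Sun's $\ell^p$ theory of localized monotone equations is valid. On the first Grigorchuk group, Wiener's lemma holds for the weight $e^{|g|^\beta}$, $0<\beta<1$, exactly when $\beta\ge 0.7674\ldots$

## 1. Introduction

Sun [Su] proved that a strictly monotone equation $F(u)=y$ with localized gradient is stably solvable in every $\ell^p$, and that the Van Cittert iteration finds the solution. His theory assumes a matrix algebra for which Wiener's lemma holds, such as Jaffard's algebra [Ja]. We ask which index groups and which decay rates allow such a theory.

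### Notation

Let $G$ be a countable group. Products and powers $f^n$ in $\ell^1(G)$ are convolutions, and $f^*(g)=\overline{f(g^{-1})}$. Let $\lambda_p(f)$ be left convolution by $f$ on $\ell^p(G)$. Write $\sigma_p(f)$ and $r_p(f)$ for its spectrum and spectral radius, and put $\|f\|_*=\|\lambda_2(f)\|$. The set $\sigma_1(f)$ is the spectrum of $f$ in the algebra $\ell^1(G)$, and it contains every $\sigma_p(f)$.

For a finite symmetric set $B\ni e$, put $\gamma(B)=\lim_n \frac1n\log|B^n|$. The group has *subexponential growth* if $\gamma(B)=0$ for all such $B$.

A *weight* is a symmetric submultiplicative function $w:G\to[1,\infty)$. We consider two kinds of convolution $*$-algebras $\mathcal A$: the algebra $\mathbb CG$ of finitely supported functions, and
$$\mathcal A_{w,q}=\Big\{f:\ \sum_g|f(g)|w(g)<\infty,\ \ \sum_g|f(g)|^q<\infty\Big\}\subset\ell^1(G,w),\qquad 0<q<1 .$$
A function lies in $\ell^q$ for some $q<1$ exactly when its decreasing rearrangement is $O(j^{-s})$ for some $s>1$. This is the intrinsic form of Jaffard's condition on $\mathbb Z^d$, decay of order greater than $d$.

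Let $0\le a\in\ell^1(G)$. A matrix $T$ has *envelope* $a$ if $|T(x,y)|\le a(xy^{-1})$. A map $F$ on real $\ell^\infty(G)$ has *envelope* $a$ if $|F(u)-F(v)|\le a*|u-v|$ pointwise. It is *strictly monotone* if, for some $m_0>0$,
$$\langle F(u)-F(v),u-v\rangle\ge m_0\|u-v\|_2^2\qquad\text{whenever }u-v\in\ell^2 .$$

Here are five forms of Wiener's lemma for $\mathcal A$. In the last two, $p\in[1,\infty]\setminus\{2\}$ is any one fixed exponent.

- **(M)** If a matrix with an envelope in $\mathcal A$ is invertible on $\ell^2$, then its inverse has an envelope in $\ell^1$.
- **(N)** Let $F$ be strictly monotone, with $F(0)=0$ and envelope $a\in\mathcal A$. Then $F$ is a bijection of real $\ell^s$ for every $1\le s\le\infty$, and $F^{-1}$ has an envelope in $\ell^1$. For $u_0,y\in\ell^s$ and $0<\alpha<2m_0/\|a\|_1^2$, the iteration $u_{n+1}=u_n-\alpha(F(u_n)-y)$ converges exponentially in $\ell^s$ to $F^{-1}(y)$.
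- **(W)** $\sigma_1(f)=\sigma_2(f)$ for all $f\in\mathcal A$.
- **(H$_p$)** $\sigma_p(f)\subset\mathbb R$ for all $f=f^*\in\mathcal A$.
- **(P$_p$)** For some $\varepsilon>0$, every real $\psi=\psi^*\in\mathcal A$ with $\|\psi-\delta_e\|_*<\varepsilon$ is invertible on $\ell^p$.

### Previous results

Groups satisfying (H$_1$) for $\mathbb CG$ are called *quasi-Hermitian*. Hulanicki's work [Hu] shows that subexponential growth implies (W) for $\mathbb CG$. Only partial converses were known.

- Jenkins [Je] excluded free subsemigroups. Palma [Pa] gave further examples of failure, including some torsion groups.
- Samei and Wiersma [SW] proved that (H$_1$) and (W) are equivalent for $\mathbb CG$ and imply amenability. They deduced the converse of Hulanicki's theorem for elementary amenable groups. They asked for the $\ell^p$ analogue of their theorem, and obtained it for rapid decay and Kunze–Stein groups.
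- There are amenable groups of exponential growth without free subsemigroups, so these results leave a gap; see Nica [Ni, §8].

For the full algebra $\ell^1(G)$, Omland [Om] recently showed that $\ell^1(G)$ is Hermitian exactly when $G$ has no nontrivial ICC quotient. (ICC means that all nontrivial conjugacy classes are infinite.) His counterexamples are infinite series with no control on spatial decay. They do not decide the question for $\mathbb CG$ or for a prescribed weight.

For weighted algebras and matrices there are many sufficient conditions, such as those in [Py, Ja, FGL, SS, CW]. I know of no earlier criterion that is both necessary and sufficient on general groups.

### New results

**Theorem A.** *For $\mathcal A=\mathbb CG$, each of the five properties is equivalent to subexponential growth of $G$. Moreover, for every finite symmetric $B\ni e$ and every $1\le p\le\infty$,*
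$$\lim_{R\to\infty}\frac1R\log\ \sup_{0\neq f,\ \operatorname{supp}f\subset B^R}\frac{r_p(f)}{\|f\|_*}=\Big|\frac1p-\frac12\Big|\,\gamma(B).\tag{1}$$

Thus the quasi-Hermitian countable groups are exactly those of subexponential growth. The statement about (H$_p$) answers the question of Samei and Wiersma for these groups, since the spectrum of $f$ in their algebra $\mathrm{PF}_p^*(G)$ lies between $\sigma_p(f)$ and $\sigma_1(f)$.

Let $H$ denote Shannon entropy. Call a stationary sequence $X_1,X_2,\dots$ of $G$-valued random variables *$w$-admissible* if $H(X_1)<\infty$ and $\mathbb E\log w(X_1)<\infty$. Put $Y_n=X_1\cdots X_n$. The *asymptotic entropy* $h=\lim H(Y_n)/n$ exists by subadditivity.

**Theorem B.** *Let $w$ be any weight on $G$ and let $0<q<1$. For $\mathcal A=\mathcal A_{w,q}$, each of the five properties holds if and only if every $w$-admissible sequence has $h=0$.*

For $G=\mathbb Z^d$ and $w=1$, property (W) is the classical Wiener lemma. So (N) holds, which gives Sun's solvability and convergence theorems for Jaffard envelopes on $\mathbb Z^d$ without differentiability.

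**Corollary C.** *Suppose that $\ell^1(G,w)$ is Hermitian, or is inverse-closed in $\mathcal B(\ell^2(G))$. Then every probability measure on $G$ with finite entropy and finite $\log w$-moment has trivial Poisson boundary.*

Every countable group with a nontrivial ICC quotient has a finite-entropy measure with nontrivial Poisson boundary [FHTV]. So the case $w=1$ recovers the main implication of Omland's theorem for countable groups, by a different method.

**Corollary D.** *Let $G$ be the first Grigorchuk group, with word length $|\cdot|$. Let $\alpha_0=\log2/\log x_0\approx0.7674$, where $x_0$ is the positive root of $x^3-x^2-2x-4$. For $0<\beta<1$, the algebra $\ell^1(G,e^{|g|^\beta})$ is inverse-closed in $\mathcal B(\ell^2(G))$ if and only if $\beta\ge\alpha_0$.*

*For $\beta<\alpha_0$ and every $p\ne2$, this algebra contains a real kernel that is positive and invertible on $\ell^2$ but is not invertible on $\ell^p$.*

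In particular, on this group the theorems of Jaffard and Sun fail for every order of polynomial decay, although (M) and (N) hold for finite range.

The main idea is the following. If the coefficients of $f$ are monomials in independent phases, then each coefficient of $f^n$ is a polynomial with nonnegative *integer* coefficients. Its Mahler measure cannot be small, whatever relations hold in $G$. This replaces the freeness and separation properties used in earlier constructions.

## 2. Reduction to two estimates

For $0\le a\in\mathcal A$, let $b_0=\delta_e$ and
$$b_n(g)=\sup\,|(T_1\cdots T_n)(gy,y)| .$$
The supremum is over $y\in G$ and all contractions $T_i$ of $\ell^2$ with envelope $a$. Then $b_n\le a^n$, and $b_n$ is a common envelope of all these products. Consider two statements.

- **(U)** For every $0\le a\in\mathcal A$, $\ \limsup_n\|b_n\|_1^{1/n}\le1$.
- **(L)** For every $1\le p<2$, $\ \sup_{0\ne f\in\mathcal A}r_p(f)/\|f\|_*=\infty$.

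**Proposition 1.** *If (U) holds, then all five properties hold, for every $p$.*

*Proof.* For (M), let $T$ be invertible and put $Q=I-T^*T/\|T\|^2$. This matrix has an envelope in $\mathcal A$, and $\|Q\|\le\kappa$ for some $\kappa\in(0,1)$. Apply (U) to an envelope of $Q/\kappa$. Then $\sum Q^n$ has the envelope $\sum\kappa^nb_n\in\ell^1$, so $T^{-1}=\|T\|^{-2}\sum Q^nT^*$ also has an envelope in $\ell^1$.

The inverse of a convolution operator commutes with right translations. Hence (M) implies (W). Since $\sigma_p\subset\sigma_1$, (W) implies (H$_p$) and (P$_p$).

For (N), we first claim that for all $u,v$ there is a real matrix $A$ with envelope $a$ such that
$$F(u)-F(v)=A(u-v),\qquad \langle A\xi,\xi\rangle\ge m_0\|\xi\|_2^2\quad\text{for real }\xi\in\ell^2 .\tag{2}$$
For a finite $\Lambda\subset G$, mollify the map $\xi\mapsto F(v+\xi)|_\Lambda$ on $\mathbb R^\Lambda$. The Jacobian of the mollified map has envelope $a$ and satisfies the lower bound in (2). Average this Jacobian along the segment from $0$ to $(u-v)1_\Lambda$. Now take entrywise subsequential limits, first removing the mollification and then letting $\Lambda\uparrow G$. Dominated convergence gives (2).

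Choose $\kappa\in(0,1)$ with $\kappa^2\ge1-2\alpha m_0+\alpha^2\|a\|_1^2$. Every such $A$ satisfies $\|I-\alpha A\|\le\kappa$. Apply (U) to $(\delta_e+\alpha a)/\kappa$. For $\Phi(u)=u-\alpha(F(u)-y)$, repeated use of (2) gives
$$\|\Phi^n(u)-\Phi^n(v)\|_s\le\kappa^n\|b_n\|_1\,\|u-v\|_s .$$
Thus $\Phi$ has a unique fixed point in $\ell^s$, and its iterates converge to it exponentially.

Finally, $A^{-1}=\alpha\sum(I-\alpha A)^n$ has the envelope $\alpha\sum\kappa^nb_n$, which does not depend on $u,v$. By (2), this is an envelope of $F^{-1}$. ∎

**Proposition 2.** *If (L) holds, then all five properties fail, for every $p\ne2$.*

*Proof.* Let $1\le p<2$ and $K>0$. Choose $f\in\mathcal A$ with $r_p(f)>K\|f\|_*$. The spectral radius of a holomorphic operator-valued function is subharmonic [Ve]. Hence there is $\zeta$ with $|\zeta|=1$ and $r_p(f+\zeta\bar f)\ge r_p(f)$. The kernel $f_1=\zeta^{-1/2}(f+\zeta\bar f)$ is real, and $\|f_1\|_*\le2\|f\|_*$.

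Take $z\in\sigma_p(f_1)$ of maximal modulus. It is a boundary point of the spectrum, hence an approximate eigenvalue. Put
$$t=(\delta_e-f_1/\bar z)(\delta_e-f_1/z),\qquad \psi=t^*t .$$
Then $\psi=\psi^*\in\mathcal A$ is real, $\lambda_p(\psi)$ is not bounded below, and $\|\psi-\delta_e\|_*\le(1+2/K)^4-1$. Since $K$ is arbitrary, (P$_p$) fails. So do (W) and (M), and so does (N), with $F(u)=\psi*u$.

For (H$_p$) we interpolate, as in [SW]. Choose $p<s<2$. By the above there is a real $\psi=\psi^*\in\mathcal A$ with $0\in\sigma_s(\psi)$ and $0\notin\sigma_2(\psi)$. Suppose $\sigma_p(\psi)\subset\mathbb R$. Then $\varphi=\exp(-\psi^2)\in\ell^1(G)$ satisfies
$$r_p(\varphi)\le1,\qquad r_2(\varphi)<1,\qquad r_s(\varphi)\ge1 .$$
This contradicts the Riesz–Thorin inequality $r_s\le r_p^\theta r_2^{1-\theta}$, where $0<\theta<1$.

For real $\psi=\psi^*$, conjugate exponents give the same spectrum. This covers $p>2$. ∎

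## 3. Random kernels

Let $(x_j)$ be countably many independent random variables, with $x_j$ uniform on the circle $|x|=\rho_j>0$. Let $I$ be a countable set of *letters*. Assign to each letter $i$ an element $s_i\in G$ and a monomial $M_i$ in the $x_j$, with coefficient one. Repetitions are allowed. The modulus $|M_i|$ is not random. Assume $\sum_i|M_i|<\infty$, and put
$$f=\sum_{i\in I}M_i\,\delta_{s_i}.\tag{3}$$
We write $\mathbb E_x$ for expectation over the $x_j$.

**Lemma 3.** *For every word $i_1\dots i_n$,*
$$\mathbb E_x\log|f^n(s_{i_1}\cdots s_{i_n})|\ \ge\ \sum_{l=1}^n\log|M_{i_l}| .$$

*Proof.* We use the classical vertex bound for the Mahler measure (cf. [Ma]). Suppose first that $I$ is finite. The coefficient in question is a polynomial $P(x)=\sum_{d\in\Delta}c_dx^d$ with positive integers $c_d$. The monomial $M_{i_1}\cdots M_{i_n}$ occurs in it.

The linear function $d\mapsto\log\rho^d$ attains its maximum over $\Delta$ at a vertex $d_0$ of the convex hull of $\Delta$. Choose an integer vector $v$ with $\langle v,d-d_0\rangle>0$ for all other $d\in\Delta$. For fixed $x$, the function
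$$\zeta\mapsto\zeta^{-\langle v,d_0\rangle}P\big((\zeta^{v_j}x_j)_j\big)$$
is a polynomial with constant term $c_{d_0}x^{d_0}$. By Jensen's formula, the mean of $\log|P((\zeta^{v_j}x_j)_j)|$ over $|\zeta|=1$ is at least
$$\log(c_{d_0}\rho^{d_0})\ge\sum_l\log|M_{i_l}| .$$
Take $\mathbb E_x$ and use the rotation invariance of each $x_j$.

For infinite $I$, exhaust $I$ by finite sets containing $i_1,\dots,i_n$. The corresponding logarithms converge pointwise and are bounded above by $n\log\sum|M_i|$. The reverse Fatou lemma finishes the proof. ∎

**Lemma 4.** *For each $n$, let $i_1\dots i_n$ be a random word, independent of $x$, with product $V_n=s_{i_1}\cdots s_{i_n}$. Suppose that $H(V_n)<\infty$ and $\mathbb E\sum_{l}\log(1/|M_{i_l}|)\le nC$. Then for $1\le p<\infty$,*
$$\mathbb E_x\log r_p(f)\ \ge\ \frac1p\limsup_n\frac{H(V_n)}n-C .$$

*Proof.* Let $\nu$ be the law of $V_n$. By concavity of the logarithm,
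$$\log\|f^n\|_p^p\ \ge\sum_{\nu(g)>0}\nu(g)\log\frac{|f^n(g)|^p}{\nu(g)}=H(V_n)+p\sum_{\nu(g)>0}\nu(g)\log|f^n(g)| .$$
Lemma 3 now gives $\mathbb E_x\log\|f^n\|_p\ge H(V_n)/p-nC$. Fubini's theorem applies because the logarithms are bounded above. Finally,
$$\|f^n\|_p\le\|\lambda_p(f)^n\|\le\Big(\sum|M_i|\Big)^n .$$
Divide by $n$ and apply the reverse Fatou lemma. ∎

For probability kernels, a related comparison of $\ell^p$ spectral radii with entropy appears in [ALSW].

We next need a kernel of the form (3) whose operator norm shows square-root cancellation. The construction is in the spirit of Rudin and Shapiro. Let $S\subset G$ have $N\ge1$ elements and let $k\ge2$. Let $Z=(Z_{uv})_{u,v\in S}$ have independent entries, uniform on the unit circle. Put
$$\phi_{S,k}=N^{-(k+1)/2}\sum_{u_1,\dots,u_k\in S}Z_{u_1u_2}Z_{u_2u_3}\cdots Z_{u_{k-1}u_k}\,\delta_{u_1\cdots u_k}.\tag{4}$$
This has the form (3), with variables $x_{uv}=N^{-(k+1)/(2k-2)}Z_{uv}$. Its letters are the tuples $(u_1,\dots,u_k)$, each of modulus $N^{-(k+1)/2}$.

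**Lemma 5.** *There is an absolute constant $C_0$ such that $\mathbb E_x\log(1+\|\phi_{S,k}\|_*)\le C_0k$.*

*Proof.* On $\ell^2(G)^S$, let $D$ be the diagonal unitary with entries $\lambda_2(\delta_u)$, and let $Z$ act as a scalar block matrix. Let $J:\ell^2(G)\to\ell^2(G)^S$ be the diagonal embedding, so $\|J\|=\sqrt N$. Then
$$\lambda_2(\phi_{S,k})=N^{-(k+1)/2}J^*D(ZD)^{k-1}J .$$
Hence $\|\phi_{S,k}\|_*\le(\|Z\|/\sqrt N)^{k-1}$.

A real $N\times N$ matrix with independent centered entries bounded by $1$ has expected norm $O(\sqrt N)$ [La]. Apply this to the real and imaginary parts of $Z$, and use $\log(1+t^{k-1})\le(k-1)t$ for $t\ge0$. ∎

## 4. Proof of Theorem A

Write $\gamma=\gamma(B)$, and let $D_p(R)$ be the supremum in (1). Since $r_p(f)=r_{p'}(f^*)$ for conjugate exponents, we may assume $1\le p\le2$.

*Upper bound.* If $f$ is supported in $B^R$, then
$$\|f^n\|_1\le|B^{Rn}|^{1/2}\|f^n\|_2\le|B^{Rn}|^{1/2}\|f\|_*^n .$$
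So $r_1(f)\le e^{R\gamma/2}\|f\|_*$. The Riesz–Thorin inequality $r_p\le r_1^{2/p-1}r_2^{2-2/p}$ gives $D_p(R)\le e^{R\gamma(1/p-1/2)}$.

*Lower bound.* Fix $k\ge2$. Put $m=\lfloor R/k\rfloor$ and $\phi=\phi_{B^m,k}$, which is supported in $B^R$. Every element of $B^{kmn}$ is the product of a word with $n$ letters. Choose one word for each element, and take $V_n$ uniform on $B^{kmn}$. Lemmas 4 and 5 give
$$\mathbb E_x\log\frac{r_p(\phi)}{1+\|\phi\|_*}\ \ge\ \frac{km\gamma}p-\frac{k+1}2\log|B^m|-C_0k .$$
Some realization attains at least the expectation, so the right side is a lower bound for $\log D_p(R)$. Therefore
$$\liminf_{R\to\infty}\frac{\log D_p(R)}R\ge\Big(\frac1p-\frac{k+1}{2k}\Big)\gamma .$$
Letting $k\to\infty$ proves (1).

If $\gamma(B)>0$ for some $B$, then (1) gives (L). If $G$ has subexponential growth and $a$ is supported in $B$, then $b_n\le1_{B^n}$, which gives (U). Propositions 1 and 2 complete the proof. ∎

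## 5. Theorem B: positive entropy implies (L)

Let $(X_i)$ be $w$-admissible with $h>0$.

**Step 1: we may assume that the sequence is ergodic.** Let $\Theta$ be its ergodic component. It is shift-invariant, so it is a function of $X_2,X_3,\dots$. By the chain rule, both $\frac1nH(X_1,\dots,X_n)$ and $\frac1nH(X_1,\dots,X_n\mid\Theta)$ converge to $H(X_1\mid X_2,X_3,\dots)$. Hence the mutual information satisfies
$$H(Y_n)-H(Y_n\mid\Theta)=I(Y_n;\Theta)\le I(X_1,\dots,X_n;\Theta)=o(n).$$

Almost every component $\theta$ is $w$-admissible. Also $H_\theta(Y_n)/n\le H_\theta(X_1)$, and the right side is integrable in $\theta$. By dominated convergence, $h$ is the average of the asymptotic entropies of the components. So some admissible ergodic component has positive asymptotic entropy.

**Step 2: typical sets.** *For every $\varepsilon>0$ there are sets $S_m\subset G$ with $\mathbb P(Y_m\in S_m)\to1$ and $|S_m|\le e^{(h+\varepsilon)m}$ for large $m$.*

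Let $\nu_j$ be the law of $Y_j$, with $\nu_0=\delta_e$. Fix $r$ with $H(\nu_r)<r(h+\varepsilon/2)$. For $m\ge r$ and $0\le j<r$, write $m=j+lr+j'$ with $0\le j'<r$. Define the probability measure $\mu_j=\nu_j*\nu_r^{\,l}*\nu_{j'}$.

Cut $X_1,\dots,X_m$ into the corresponding blocks. The number $\mu_j(Y_m)$ is at least the product of the masses of the block products. As $j$ varies, each window of length $r$ occurs exactly once as a block. Therefore
$$\min_j\log\frac1{\mu_j(Y_m)}\le\frac1r\sum_{i=0}^{m-r}\log\frac1{\nu_r(X_{i+1}\cdots X_{i+r})}+\xi_m .$$
Here $\xi_m\ge0$ comes from the end blocks, and $\sup_m\mathbb E\xi_m<\infty$. By the ergodic theorem, the right side is at most $m(h+\varepsilon/2)$ with probability tending to $1$. Take
$$S_m=\{g:\max_j\mu_j(g)\ge e^{-m(h+\varepsilon/2)}\}.$$
This set has at most $re^{m(h+\varepsilon/2)}$ elements.

**Step 3: the kernel.** Fix $1\le p<2$. Choose $k\ge2$ and $\varepsilon>0$ such that
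$$\chi:=\frac{kh}p-\frac{k+1}2(h+\varepsilon)>0 .$$
Define $a(g)=\nu_1(g)^{1/q}/w(g)$ and $c(g)=-\log a(g)\ge0$. Then $a\in\mathcal A_{w,q}$, $\|a\|_1\le1$, and
$$\mathbb E\,c(X_1)=H(X_1)/q+\mathbb E\log w(X_1)<\infty .$$
For large $m$, let $\tau$ be the $km$-th convolution power of $a$. Put
$$f=\phi+\sum_{\tau(t)>0}z_t\,\tau(t)\,\delta_t,\qquad \phi=\phi_{S_m,k},$$
where the $z_t$ are further independent uniform phases. Every realization lies in $\mathcal A_{w,q}$ and satisfies $\|f\|_*\le1+\|\phi\|_*$. The kernel has the form (3): it has the letters of $\phi$, and one extra letter of modulus $\tau(t)$ for each $t\in\operatorname{supp}\tau$.

**Step 4: the random word.** Cut $X_1,\dots,X_{kmn}$ into $n$ blocks of length $km$. Cut each block into $k$ pieces of length $m$.

- If the products $u_1,\dots,u_k$ of the pieces all lie in $S_m$, encode the block by the letter $(u_1,\dots,u_k)$.
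- Otherwise call the block *bad*, and encode it by the extra letter $t$ equal to its product. The modulus $\tau(t)$ is at least $\prod a(X_i)$, the product taken over the block.

The resulting word has product $V_n=Y_{kmn}$, so $H(V_n)/n\to kmh$.

Let $\mathcal E$ be the event that the first block is bad. By stationarity, Lemma 4 applies with
$$C=\frac{k+1}2\log|S_m|+\sum_{i=1}^{km}\mathbb E\big[c(X_i)1_{\mathcal E}\big].$$
We have $\mathbb P(\mathcal E)\le k\,\mathbb P(Y_m\notin S_m)\to0$. The variables $c(X_i)$ are identically distributed and integrable, so the last sum is $o(m)$. Lemmas 4 and 5 give
$$\mathbb E_x\log\frac{r_p(f)}{1+\|\phi\|_*}\ge\chi m-o(m)\longrightarrow\infty .$$
This proves (L). By Proposition 2, all five properties fail.

## 6. Theorem B: zero entropy implies (U)

Suppose that (U) fails. Then there are $0\le a\in\mathcal A_{w,q}$ and $\eta>0$ such that $\|b_n\|_1\ge e^{4\eta n}$ for infinitely many $n$. We construct a $w$-admissible sequence with $h\ge\eta$. The averaging step follows Misiurewicz's proof of the variational principle.

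**Step 1: a cost function.** On $\Omega=\operatorname{supp}a$ define
$$c(g)=\frac12\log w(g)+\frac{1-q}2\log\frac{\|a\|_1}{a(g)}\ \ge0 .$$
Its sublevel sets are finite. By Cauchy–Schwarz,
$$\sum_g a(g)e^{c(g)}=\|a\|_1^{(1-q)/2}\sum_g\big(a(g)w(g)\big)^{1/2}a(g)^{q/2}<\infty .\tag{5}$$
Gibbs' inequality gives $H(X)\le\mathbb E\log(\|a\|_1/a(X))$ for $\Omega$-valued $X$. So every stationary $\Omega$-valued sequence with $\mathbb E\,c(X_1)<\infty$ is $w$-admissible.

**Step 2: a cheap pattern with many products.** Choose a finite nonempty $S\subset\Omega$ with $\sum_{g\notin S}a(g)\le\eta$. The *pattern* of a word in $\Omega^n$ is obtained by replacing each entry that lies in $S$ by a symbol $\circ$. Set $a(\circ)=1+\eta$ and $c(\circ)=\max_Sc$.

For a pattern $\pi$, put $a(\pi)=\prod a(\pi_i)$ and $c(\pi)=\sum c(\pi_i)$. Let $\Sigma_\pi\subset G$ be the set of products of the words with pattern $\pi$. Then $|\Sigma_\pi|\le|S|^n$.

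Let $T$ be a contraction with envelope $a$. Write $T=T^\circ+\sum_{t\in\Omega\setminus S}T^t$, where $T^t$ keeps only the entries with $xy^{-1}=t$. Then $\|T^t\|\le a(t)$, and hence $\|T^\circ\|\le1+\eta$.

In the expansion of $T_1\cdots T_n$, the term $T_1^{\pi_1}\cdots T_n^{\pi_n}$ has norm at most $a(\pi)$. Its $(x,y)$ entry vanishes unless $xy^{-1}\in\Sigma_\pi$. Therefore
$$\|b_n\|_1\le\sum_\pi a(\pi)\,|\Sigma_\pi| .\tag{6}$$

We have $\sum_\pi a(\pi)\le(1+2\eta)^n\le e^{2\eta n}$. By (5), $\sum_\pi a(\pi)e^{c(\pi)}=K^n$ for some finite $K$. Put $M=\log(K|S|)$. The patterns with $c(\pi)>Mn$ contribute at most $1$ to (6).

If all remaining patterns had $|\Sigma_\pi|<e^{\eta n}$, we would get $\|b_n\|_1\le1+e^{3\eta n}$. So for infinitely many $n$ there is a pattern $\pi$ of length $n$ with
$$c(\pi)\le Mn,\qquad|\Sigma_\pi|\ge e^{\eta n}.$$

**Step 3: a stationary limit.** For such an $n$, take a random word $(W_1,\dots,W_n)$ with pattern $\pi$ whose product is uniform on $\Sigma_\pi$. Extend it periodically. Let $U$ be independent of it and uniform on $\{0,\dots,n-1\}$, and put $X^{(n)}_i=W_{U+i}$.

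This sequence is stationary, and $\mathbb E\,c(X_1^{(n)})\le M$. Since $c$ has finite sublevel sets, the finite-dimensional laws are tight. Along a subsequence they converge in total variation to those of a stationary sequence $(X_i)$. By Fatou's lemma $\mathbb E\,c(X_1)\le M$, so $(X_i)$ is $w$-admissible.

**Step 4: the limit has positive entropy.** Fix $m$ and $0\le j<m$. Cut $W_1\cdots W_n$ after the positions congruent to $j$ modulo $m$. Each $W_i$ takes at most $|S|$ values, so
$$\eta n\le H(W_1\cdots W_n)\le2m\log|S|+\sum_{\substack{0\le u\le n-m\\ u\equiv j\ (m)}}H(W_{u+1}\cdots W_{u+m}).$$

Let $Y_m^{(n)}$ and $\Pi_m^{(n)}$ be the product and the pattern of $(X_1^{(n)},\dots,X_m^{(n)})$. The pattern is a function of $U$. Summing the last inequality over $j$ and dividing by $n$, we obtain
$$H\big(Y^{(n)}_m\mid\Pi^{(n)}_m\big)\ge H\big(Y^{(n)}_m\mid U\big)\ge\eta m-\frac{2m^2\log|S|}n .$$

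The quantity
$$H(Y_m\mid\Pi_m)=\sum_{\pi'}\mathbb P(\Pi_m=\pi')\,H(Y_m\mid\Pi_m=\pi')$$
depends continuously, in total variation, on the law of $(X_1,\dots,X_m)$. Indeed, each summand is a continuous function of finitely many probabilities, and it is at most $\mathbb P(\Pi_m=\pi')\,m\log|S|$.

Passing to the limit gives $H(Y_m)\ge H(Y_m\mid\Pi_m)\ge\eta m$ for every $m$. Thus $h\ge\eta$.

So if all $w$-admissible sequences have $h=0$, then (U) holds. Together with Proposition 1 and Section 5, this proves Theorem B. ∎

## 7. Proofs of the corollaries

We use the entropy criterion [KV, De]: a probability measure of finite entropy has trivial Poisson boundary if and only if its i.i.d. sequence has $h=0$.

*Proof of Corollary C.* If $\ell^1(G,w)$ is Hermitian, then (H$_1$) holds for $\mathcal A_{w,q}$. If it is inverse-closed, then (W) holds. Apply Theorem B to i.i.d. sequences. ∎

*Proof of Corollary D.* Put $w(g)=e^{|g|^\beta}$.

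Suppose $\beta<\alpha_0$. Erschler and Zheng [EZ] construct, for every $\varepsilon>0$, a probability measure $\mu$ on $G$ with finite entropy, nontrivial Poisson boundary, and
$$\mu\{|g|\ge r\}\le C_\varepsilon r^{-\alpha_0+\varepsilon}\qquad(r\ge1).$$
For $\varepsilon<\alpha_0-\beta$, its i.i.d. sequence is $w$-admissible and has $h>0$. By Theorem B, (P$_p$) fails for every $p\ne2$. This proves both negative assertions.

Suppose $\beta\ge\alpha_0$. This direction is an argument of Pytlik's type [Py, SS], included for completeness. Balls of radius $R\ge1$ have at most $\exp(CR^{\alpha_0})$ elements [Ba]. So $w^{-s}\in\ell^2$ for some $s>0$. With $\theta=s/(1+s)$, Hölder's inequality gives
$$\|\varphi\|_1\le\|\varphi w\|_1^\theta\,\|\varphi w^{-s}\|_1^{1-\theta}\le C'\|\varphi w\|_1^\theta\,\|\varphi\|_2^{1-\theta},$$
where products with $w$ are pointwise. Let $r_w$ be the spectral radius in $\ell^1(G,w)$. Taking $\varphi=f^n$ gives $r_1(f)\le r_w(f)^\theta r_2(f)^{1-\theta}$.

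For every $\varepsilon>0$ there is $C_\varepsilon$ with $t^\beta\le C_\varepsilon+\varepsilon t$ for $t\ge0$. Since $t^\beta$ is subadditive, it follows that
$$\Big(\sum_i t_i\Big)^\beta\le C_\varepsilon+\sum_i\min(\varepsilon t_i,t_i^\beta).$$
Hence $r_w(f)\le\sum_g|f(g)|e^{\min(\varepsilon|g|,|g|^\beta)}$, which tends to $\|f\|_1$ as $\varepsilon\to0$. Applying this to powers of $f$ gives $r_w=r_1$, and therefore $r_w\le r_2$.

If $f\in\ell^1(G,w)$ is invertible on $\ell^2$, the series $\|f\|_*^{-2}\sum_n(\delta_e-f^*f/\|f\|_*^2)^nf^*$ thus converges in $\ell^1(G,w)$ to its inverse. ∎

**Scope.** Corollary C shows that zero entropy is necessary for the full algebra $\ell^1(G,w)$, and Theorem B gives the same for all admissible stationary sequences. Our proof of sufficiency uses $q<1$, in Step 1 of Section 6. I do not know whether sufficiency holds at $q=1$ for every weight. Discreteness cannot be dropped from Theorem A, since the $ax+b$ group is Hermitian and has exponential growth (see [SW]).
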